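# Hyperbolicity or heterodimensional cycles for partially hyperbolic maps in the $C^2$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider partially hyperbolic diffeomorphisms of closed 3-manifolds, and partially hyperbolic endomorphisms of the two-torus with expanding linear part, which preserve an orientation of the center bundle. We prove that every such map is $C^2$-approximated by one that has a trapping region, is uniformly hyperbolic, or has a heterodimensional cycle. In particular, Palis's density conjecture holds in the $C^2$ topology for the robustly transitive maps of these classes. We also prove that a $C^3$ map of these classes which is conjugate to an Anosov or expanding map is $C^2$-structurally stable only if it is itself Anosov or expanding.

## 1. Introduction

The classical robustly transitive systems come in two kinds. Some are uniformly hyperbolic. The others, starting with the examples of Shub and Mañé, have periodic points of different indices. Andersson and Ranter [AR] ask for a description of the robustly transitive maps of $\mathbb T^2$ homotopic to an expanding map, as a first step towards the same question for derived-from-Anosov diffeomorphisms of $\mathbb T^3$. Their own example is of the second kind. Any such description has to answer the following question.

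**Problem 1.1.** Is there an open set of transitive maps that are of neither kind?

A conjecture of Palis [P] predicts that there is not. It says that, in every $C^r$ topology, a diffeomorphism can be approximated by one that is hyperbolic, has a homoclinic tangency, or has a heterodimensional cycle. Partial hyperbolicity with one-dimensional center excludes tangencies, so only cycles should remain.

In the $C^1$ topology this prediction is well understood for transitive systems. Mañé's ergodic closing lemma [M1] turns a lack of hyperbolicity into a periodic orbit with a small exponent, and Franks' lemma [F] changes the sign of that exponent. See [PS1, CPu] for much more general $C^1$ results. But Franks' lemma is false in the $C^2$ topology [PS3]. Here we answer Problem 1.1 in that topology for the two classes of maps discussed in [AR], under an orientation hypothesis, and on every 3-manifold.

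Let $\mathcal P$ be the space of $C^2$ maps of one of the following types, whose center bundle $E^c$ has an orientation preserved by the derivative.

- **(D)** Diffeomorphisms of a closed connected 3-manifold $M$ with a dominated splitting into lines $E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted and $E^u$ is uniformly expanded.
- **(E)** Non-invertible local diffeomorphisms of $M=\mathbb T^2$ with an invariant expanded cone field, as in [AR]. Here we put $E^s=0$.

We do not assume dynamical coherence. We call $f$ *hyperbolic* if it is Anosov in case (D), or uniformly expanding in case (E). A *trapping region* is a nonempty open set $O\ne M$ with $f(\overline O)\subset O$. A *heterodimensional cycle* is a pair of hyperbolic periodic orbits of different indices such that the unstable set of each meets the stable set of the other.

**Theorem A.** *Let $f\in\mathcal P$, with expanding linear part in case (E). Every $C^2$ neighbourhood of $f$ contains a map that has a trapping region, is hyperbolic, or has a heterodimensional cycle.*

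Transitive maps have no trapping region. As a consequence:

**Corollary A.** *Among the $C^2$-robustly transitive maps in the setting of Theorem A, those that are hyperbolic or have a heterodimensional cycle are $C^2$-dense. Those that are hyperbolic or have hyperbolic periodic points of two different indices are $C^2$-open and dense.*

The closest results are in the $C^1$ topology. The $C^1$ version of Theorem A for diffeomorphisms follows from Crovisier and Pujals [CPu]. Crovisier and Potrie [CPo] recently proved that, $C^1$-openly and densely, the absence of a trapping region implies robust transitivity, and they ask what survives in higher regularity. There, Gan and Shi [GS] proved a closing lemma, and Shi and Wang [SW] a chain connecting lemma, by pushing along the center. We use their idea in §2.1. These lemmas create periodic orbits but do not control their multipliers, which is the issue in Theorem A.

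Our proof compares two sums. Suppose that the points of a periodic orbit are the centers of disjoint balls of radii $r_i$. A $C^2$-small perturbation can change the logarithm of the center multiplier by a fixed multiple of $\sum r_i$. On the other hand, along a $C^3$ orbit the center dynamics at scale $r_i$ is Möbius up to an error of order $\sum r_i^2$. If hyperbolicity fails, an extremal argument gives orbit segments with disjoint balls for which the second sum is small and the first is huge. We close them up at a much smaller cost.

Three ingredients are adapted from elsewhere. Conformal measures are used for circle diffeomorphisms in [DY]. Splitting a periodic orbit at a close return is standard in ergodic optimization [C]. The extremal argument is modelled on Zalcman's rescaling lemma.

### 1.1. Structural stability

Mañé [M3] proved that $C^1$-structurally stable diffeomorphisms satisfy Axiom A. Our method gives a case of the corresponding $C^2$ statement, with no genericity assumption.

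**Theorem B.** *Let $f\in\mathcal P$ be of class $C^3$ and topologically conjugate to an Anosov diffeomorphism or an expanding map. Then $f$ is $C^2$-structurally stable if and only if it is hyperbolic.*

We make no claim about the dynamics inside a trapping region, about centers without an invariant orientation, or about the $C^r$ topology for $r>2$.

## 2. Some preliminaries

Throughout this section $f\in\mathcal P$ is of class $C^3$. In case (E), a point is always taken together with a pre-orbit, which varies continuously along paths. This defines $E^u$, the strong unstable leaves $W^{uu}$, and negative iterates. In that case the local strong stable leaf $W^{ss}_\delta(x)$ is $\{x\}$.

We write $x_i=f^i(x)$ and
$$\rho_n(x)=\|Df^n|E^c_x\|\qquad(n\in\mathbb Z).$$
For a periodic orbit $P$ of period $n$, put $\ell(P)=\log\rho_n$. The constants $C>0$ and $\theta\in(0,1)$ may change from line to line, but never depend on the length of an orbit. A *u-curve* is a curve tangent to the unstable cones.

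We use the following standard facts.

- The invariant cones persist for sequences of maps $C^1$-close to $f$. A vector whose iterates along a segment stay in the cone around one of the bundles grows like that bundle, up to a bounded factor.
- The bundles depend Hölder continuously on the orbit and on smooth parameters. So two segments whose distance decays exponentially away from the ends have comparable $\rho$, and the ratio tends to one as the distance tends to zero.
- Through each point there are $C^1$ discs of uniform radius tangent to $E^{cs}=E^s\oplus E^c$ and to $E^{cu}=E^c\oplus E^u$ [BBI]. We call them *cs-discs* and *cu-discs*. In case (E) they are center arcs and balls.

**Lemma 2.1.** *There is an open set $V$ such that every u-curve of length one meets both $V$ and $K_0=\bigcap_{n\ge0}f^{-n}(M\setminus V)$.*

*Proof.* Take finitely many, say $k$, small compact discs transverse to the unstable cones, whose union meets every u-curve of length one. Choose $N$ such that $f^N$ expands u-curves by more than $2(kN+1)$. Choose $\delta<1$ so small that the first $N$ iterates of a u-curve of length $\delta$ meet each disc at most once.

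Let $V$ be a thin neighbourhood of the discs. The points of such a curve that visit $V$ before time $N$ are covered by $kN$ arcs of total length less than $\delta/2$. One of the remaining arcs has an $N$th image longer than $\delta$. Repeating the argument gives a point of $K_0$. ∎

### 2.1. Pushing along the center

Fix a smooth unit vector field $X$ making a very small angle $\kappa$ with the positive center direction. Given a smooth $\chi:M\to[0,1]$, let $\varphi_t$ be the flow of $\chi X$, and put $g_t=\varphi_t\circ f$. When $\chi\equiv1$ we write $f_t$ instead.

Suppose that $t$ and a $g_t$-orbit $z_0,\dots,z_n$ vary with a parameter. The velocities satisfy
$$v_{i+1}=Dg_t\,v_i+\dot t\,\chi X(z_{i+1}).$$
Decompose them in the splitting of $g_t$, and measure $v^u$ and $v^s$ with adapted norms on $TM/E^{cs}$ and $TM/E^{cu}$. With $\rho_i$ computed along this orbit,
$$\frac{v_k^c}{\rho_k}=v_0^c+\dot t\sum_{i=1}^k\frac{\chi X^c(z_i)}{\rho_i},\tag{1}$$
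$$|v_0^u|\le\theta^n|v_n^u|+C\kappa|\dot t|,\qquad |v_n^s|\le\theta^n|v_0^s|+C\kappa|\dot t|.\tag{2}$$
All terms of the sum in (1) are nonnegative. This is where the orientation hypothesis matters.

To deform an orbit, we impose as many linear conditions on $(v_0,\dot t)$ as there are unknowns. An a priori bound shows that they have a unique solution, which depends continuously on the orbit. Peano's theorem then gives the deformation.

**Lemma 2.2.** *Let $z_0,\dots,z_n$ be an $f$-orbit with $d=d(z_0,z_n)$ small. Suppose that $\chi=1$ on $B(z_0,Cd)$ and that $g_t$ is $C^1$-close to $f$ for $|t|\le Cd$. Then the orbit can be deformed in unit time into a $g_t$-orbit with $z_n=z_0$, in such a way that $v_0^c=0$ and $|v_0|+|v_n|+|\dot t|\le Cd$.*

*Proof.* In a chart, impose $v_0^c=0$ and $v_n-v_0=\zeta$, where $\zeta$ is the initial value of $z_0-z_n$. Put $m=|v_0|+|v_n|+|\dot t|$. The bundles $E^{cs}$ and $E^{cu}$ almost agree at the two ends, so (2) gives
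$$|v_0|+|v_n|\le C|\zeta|+(C\kappa+o(1))m.$$
The last term of (1) gives $|\dot t|\le C|v_n|$. Hence $m\le C|\zeta|$. ∎

**Lemma 2.3.** *Let $\mathcal U\subset\mathcal P$ be an open set of maps without trapping regions. Then a generic $C^\infty$ map in $\mathcal U$ is transitive and has dense periodic points.*

*Proof.* Any two points are joined by an $\varepsilon$-pseudo-orbit. Write it as $z_{i+1}=h_i(f(z_i))$, with $h_i$ at $C^2$ distance $O(\varepsilon)$ from the identity. Deform all the $h_i$ to the identity, with $\chi\equiv1$. This adds a term $O(\varepsilon)$ to each velocity equation.

Impose $v_0\in E^u$ and $v_n\in E^s$. Then (1) gives $|\dot t|\le C\varepsilon$, and (2) gives $|v_0|+|v_n|\le C\varepsilon$. For a closed pseudo-orbit impose instead $v_0=v_n$ and $v_0^c=0$. Then $|\dot t|\le C(\varepsilon+|v_n|)$, and we conclude as in Lemma 2.2.

Thus the open conditions of having an orbit from one given ball to another, and of having a hyperbolic periodic point in a given ball, are dense. ∎

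**Lemma 2.4.** *Let $f$ be transitive, let $K=f(K)$ be compact, and let $x,y$ have their orbits in $K$. Suppose that $W^{uu}(y)\not\subset K$ and that some $b\notin K$ has an iterate in $W^{ss}_{loc}(x)$. Then some $g$, arbitrarily $C^2$-close to $f$ and equal to $f$ near $K$, has a full orbit not contained in $K$ with the following property. Up to shifts of time, its far past lies in the local strong unstable leaves of the $y_{-i}$, and its far future in the local strong stable leaves of the $x_i$.*

*Proof.* Choose $a'\in W^{uu}(y)\setminus K$ outside the forward orbit of $b$. If $a'$ occurs again in its pre-orbit, pass to its earliest occurrence. Let $a$ be its predecessor. Take $\chi=1$ near $a'$ and $b$, with support disjoint from $K$, from the $a_{-i}$ with $i\ge0$, and from the $b_i$ with $i\ge1$. Let $\Gamma^u\ni a$ and $\Gamma^s\ni b$ be very small pieces of strong leaves. It is enough to find a $g_t$-orbit from $\Gamma^u$ to $\Gamma^s$.

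Take a long $f$-orbit from $B(a,\varepsilon)$ to $B(b,\varepsilon)$. Translate $\Gamma^u$ and $\Gamma^s$ so that they pass through its ends. Then move them back, keeping the ends on them. This means that $|v_0|\le C(|v_0^u|+\varepsilon)$ and $|v_n|\le C(|v_n^s|+\varepsilon)$. The first and last terms of (1) give $|\dot t|\le C(|v_0|+|v_n|)$. By (2), all three quantities are $O(\varepsilon)$. ∎

### 2.2. Tame segments

Along an orbit we use exponential charts whose axes are unit vectors of the invariant bundles. The point $y$ of the center axis at $x$ is sent to a point with center coordinate
$$\rho_1(x)\big(y+\alpha(x)y^2\big)+O(y^3).$$
This defines a Hölder function $\alpha$ of the orbit.

Give a segment $x_0,\dots,x_n$ *radii* $r_i=r_0\rho_i(x_0)$, and put
$$A_k=\sum_{i<k}r_i\alpha(x_i),\qquad \|A\|=\max_k|A_k|,\qquad R=\max_i r_i,\qquad \mathcal E=R+\sum_i r_i^2 .$$
The segment is *tame* if $\|A\|+\mathcal E$ is below a small threshold. This holds, for instance, if $\sum r_i$ is small. An *infinite tame orbit* is a forward orbit for which $\sum\rho_n^2<\infty$ and the sums $\sum_{i<n}\rho_i\alpha(x_i)$ are bounded.

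An $f_t$-orbit $z_0,\dots,z_n$ *follows* the segment with constant $L$ if
$$d(z_i,x_i)\le Lr_i\quad\text{for all }i,\qquad |t|\sum_i r_i^{-1}\le L .$$
Let $\beta_i$ be the angle between the center direction of $f_t$ at $z_i$ and that of $f$ at $x_i$. It tends to zero with $R$. We shall need only finitely many values of $L$, and the threshold for tameness is chosen accordingly. All constants in this subsection remain valid when $f$ is replaced by a nearby $f_t$.

**Lemma 2.5.** *Suppose that $z$ follows a tame segment. Then*
$$\Big|\log\frac{\rho_k(z_0)}{\rho_k(x_0)}\Big|\le C(\|A\|+\mathcal E+\beta_0+\beta_k).\tag{3}$$
*If $t=0$ and $z_n$ has center coordinate $ar_n$, then*
$$\log\frac{\rho_{k-n}(z_n)}{\rho_{k-n}(x_n)}=-2\log\big(1+a(A_n-A_k)\big)+O(\mathcal E+\beta_k+\beta_n).\tag{4}$$

*Proof.* Write $z_i=r_i(a_i,b_i)$, where $a_i$ is the center coordinate. Write the iterates of a center vector at $z_0$ as $\rho_i(x_0)w_i(1,p_i)$. Put $\alpha_i=\alpha(x_i)$ and $\tau_i=|t|/r_i$. Taylor's formula gives
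$$b_{i+1}=H_ib_i+O(r_i+\tau_i),\qquad p_{i+1}=H_ip_i+O(r_i),$$
where $H_i$ is the derivative on $E^s\oplus E^u$ divided by $\rho_1(x_i)$. By domination the $H_i$ form a uniformly hyperbolic sequence. Therefore
$$|b_i|+|p_i|\le C\sum_l\theta^{|i-l|}(r_l+\tau_l)+C(\theta^i+\theta^{n-i}).$$
It follows that the numbers $\delta_i=r_i(r_i+|b_i|+|p_i|+\tau_i)$ have sum $O(\mathcal E)$.

The center components satisfy
$$a_{i+1}=a_i(1+r_i\alpha_ia_i)+O(\delta_i+\tau_i),\qquad \frac{w_{i+1}}{w_i}=1+2r_i\alpha_ia_i+O(\delta_i).$$
The quantity $D_i=1+A_ia_i$ is close to one, and
$$D_{i+1}=D_i(1+r_i\alpha_ia_i)+O(\delta_i+\|A\|\tau_i).$$
So $\log(w_i/D_i^2)$ has total variation $O(\mathcal E+\|A\|\sum\tau_i)$. This proves (3).

If $t=0$, then $a_i/D_i$ also has total variation $O(\mathcal E)$. The computation remains valid with $A_i-A_n$ in place of $A_i$. Then $D_n=1$ and $1/D_k=1+a(A_n-A_k)+O(\mathcal E)$, which proves (4). ∎

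A continuity argument along paths now gives the following consequence.

> The forward iterates of a cs-disc of radius $\tau r_0$ at $x_0$, with $\tau$ bounded, stay within $C\tau r_i$ of $x_i$. So do the backward iterates of a cu-disc of radius $\tau r_n$ at $x_n$.

Indeed, as long as the iterates of a path follow the segment, (3) bounds their lengths.

**Lemma 2.6.** *There is $C_1>3$ with the following properties, for any tame segment with $d(x_0,x_n)\le\max(r_0,r_n)$.*

*(a) If $r_n\le r_0/C_1$, then $f$ has a periodic orbit with $\ell<0$.*

*(b) If $C_1^{-2}\le r_n/r_0\le C_1^2$, then some $f_t$-orbit with $z_n=z_0$ follows the segment, with a uniform constant.*

*Proof.* (a) Choose constants $1\ll L'\ll L\ll C_1$. Let $D$ be a cs-disc of radius $Lr_0$ at $x_0$. Then $n$ is large and $f^n(D)\subset B(x_0,2r_0)$. Work in the chart at $x_0$. Through each point of $D$ take a segment parallel to the unstable axis, cut so that the unstable coordinate of its $n$th image ranges over $[-L'r_0,L'r_0]$.

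These segments form a box on which the unstable coordinate is less than $r_0$ in modulus. On its image, the other coordinates are at most $CL'r_0$. The Poincaré–Miranda theorem gives a fixed point of $f^n$ in the box. Its orbit is exponentially close, away from time $n$, to the orbit of a point of $D$. Its center multiplier is therefore at most $2\rho_n(x_0)<1$.

(b) Apply Lemma 2.2 with $\chi\equiv1$. As long as all ratios $\rho_i(z_0)/\rho_i(x_0)$ lie in $[1/2,2]$, equation (1) gives $|\dot t|\sum r_i^{-1}\le C$ and $|v_i^c|\le Cr_i$. Domination gives the same bound for $v_i^s$, propagated from time $0$, and for $v_i^u$, propagated back from time $n$. So the moving orbit follows the segment. By (3), the ratios then stay close to one throughout the deformation. ∎

The Hölder bound on the angles $\beta_i$ will not be enough. The next lemma is the only place where we need the strong bundles to have dimension at most one.

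**Lemma 2.7.** *Suppose that $r\rho_i(x)\le R\le 1/2$ for $|i|\le C\log(1/R)$, and that $d(z,x)+|t|\le r$. Then the angle between $E^c_{f_t}(z)$ and $E^c_f(x)$ is at most $CR\log(1/R)$.*

*Proof.* Put $\lambda_i=\|Df^i|E^u_x\|$. Let $m$ be the first time at which $\theta^m\le R$ or $r\lambda_m$ exceeds a small constant. For $i\le m$ we have $d(z_i,x_i)\le Cr\lambda_i$, and so $\rho_i(z)\le C\rho_i(x)$.

Let $v_i$ be the iterates of a unit vector in $E^{cs}_{f_t}(z)$. Then $|v_i|\le C\rho_i(x)$. In the charts along the orbit of $x$, their unstable components satisfy
$$\Big|\frac{|v_{i+1}^u|}{\lambda_{i+1}}-\frac{|v_i^u|}{\lambda_i}\Big|\le Cr\rho_i(x)\le CR,\qquad \frac{|v_m^u|}{\lambda_m}\le C\frac{\rho_m(x)}{\lambda_m}\le CR .$$
Summing proves the estimate for $E^{cs}$. In case (D), use the inverse maps for $E^{cu}$ and intersect the two planes. ∎

## 3. Proof of Theorem A

Until §3.5 we make the following assumption.

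$(*)$ *The map $f\in\mathcal P$ is $C^3$, transitive, and has dense periodic points. Every periodic orbit of every map in a $C^2$ neighbourhood of $f$ has $\ell>0$.*

For a point $x$ of a periodic orbit, let $\gamma(x)$ be its distance to the rest of the orbit, truncated at the injectivity radius.

**Lemma 3.1.** *There are $\eta\in(0,1)$ and a $C^2$ neighbourhood $\mathcal V$ of $f$ such that every periodic orbit $P$ of a map in $\mathcal V$ satisfies*
$$\ell(P)\ge\eta\sum_{x\in P}\gamma(x).$$

*Proof.* The balls $B(x,\gamma(x)/2)$ are disjoint. Take a diffeomorphism supported in them which fixes each $x$, with derivative $e^{-\eta\gamma(x)}\mathrm{Id}$ there. It can be chosen at $C^2$ distance $O(\eta)$ from the identity. Composing with it lowers $\ell(P)$ by $\eta\sum\gamma(x)$, and the result must be positive. ∎

**Lemma 3.2.** *For every $\delta>0$ there is $N$ such that, for any cu-disc $D$ of radius $\delta$ and any $x$, some $f^i(D)$ with $0\le i\le N$ meets $W^{ss}_\delta(x)$.*

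*Proof.* Let $q$ have period $k$. In the surface $W^u(q)$, consider an extremal center curve issuing from $q$ in a given direction. Its germ is $f^{2k}$-invariant, so its iterates form an invariant ray. If the ray had finite length, its endpoint would be periodic with $\ell\le0$. Thus the rays in both directions are infinite. Saturating by strong unstable leaves, we see that $W^u(q)$ contains a cu-disc of uniform radius around $q$.

Consequently any two nearby periodic points are homoclinically related. By density and connectedness, all periodic orbits are. Choose a finite, sufficiently dense set $F$ of periodic points. The inner half of $D$ meets $W^{ss}_{loc}(q)$ for some $q\in F$, and $W^{ss}_\delta(x)$ meets the inner half of the uniform disc of some $q'\in F$. The inclination lemma concludes the proof. ∎

### 3.1. A lower bound for the multipliers

We call a compact invariant set $K$ *admissible* if $\sum_{n\ge0}\rho_n(y)=\infty$ for every $y\in M$ with $\omega(y)\subset K$. Near such a set the quadratic terms cancel on average.

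**Lemma 3.3.** *Let $K$ be admissible and $\varepsilon>0$. There is $C_\varepsilon$ such that every $f_t$-segment, with $t$ small enough and lying close enough to $K$, satisfies*
$$\Big|\sum_{i<n}\rho_i\,\alpha(x_i)\Big|\le\varepsilon\sum_{i<n}\rho_i+C_\varepsilon\max_{i\le n}\rho_i .$$

*Proof.* Otherwise, take counterexamples with $C_\varepsilon\to\infty$ and with $t$ and the distance to $K$ tending to zero. Then $\max\rho_i/\sum\rho_i\to0$. The measures $\sum\rho_i\delta_{x_i}/\sum\rho_i$ accumulate on a probability $\nu$, carried by the orbits in $K$, such that
$$\int\rho_1\cdot(\psi\circ f)\,d\nu=\int\psi\,d\nu\quad\text{for all continuous }\psi,\qquad \int\alpha\,d\nu\neq0 .$$
Put $s_n=\sum_{i<n}\rho_i$. Since $s_n\to\infty$ everywhere on $K$, the nonsingular system $(f,\nu)$ is conservative. Hurewicz's ergodic theorem [Aa, §2.2] says that $s_n^{-1}\sum_{i<n}\rho_i\,\psi\circ f^i$ converges almost everywhere to the conditional expectation of $\psi$ on the invariant sets. Apply it to $\alpha$ and to $\rho_1-1$. We obtain a point $x$ with
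$$s_n^{-1}\sum_{i<n}\rho_i\alpha(x_i)\to\bar\alpha\ne0,\qquad \rho_n/s_n\to0 .$$

Take a point $y$ on a center curve through $x$, whose center coordinate $a_0$ is small and of sign opposite to $\bar\alpha$. Let $a_i$ be the center coordinate of $y_i$. Below, $o(1)$ denotes a quantity that is uniformly small when the iterated arcs are short. While they are short,
$$\frac{\rho_{i+1}}{a_{i+1}}=\frac{\rho_i}{a_i}-(\alpha(x_i)+o(1))\rho_i .$$
By induction,
$$|a_n|\le\frac{2\rho_n}{|a_0|^{-1}+|\bar\alpha|s_n}.$$
So the arcs stay as short as we like, $a_n\to0$, and $\sum_{i<n}|a_i|\le C(1+\log s_n)$.

The logarithm of $|a_n|/(\rho_n|a_0|)$ is $\sum_{i<n}(\alpha(x_i)+o(1))a_i$. That of $\rho_n(y)/\rho_n$ is $\sum_{i<n}(2\alpha(x_i)+o(1))a_i+O(1)$. Hence $\rho_n(y)=O(\rho_ns_n^{-3/2})$. This is summable, contrary to admissibility. ∎

**Proposition 3.4.** *Let $K$ be admissible. There is $c\in(0,1)$ such that $\ell(P)\ge c$ for every periodic orbit $P$ of $f_t$, $|t|\le c$, contained in the $c$-neighbourhood of $K$.*

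*Proof.* Put $\Delta(P)=|t|+\max_{x\in P}d(x,K)$. We consider orbits with $\Delta(P)\le t_0$ and $\ell(P)$ small. Let $n$ be the period. Choose $x_0\in P$ minimizing $\sum_{i<n}\rho_i(x_0)$, and call this sum $1/u$. Then $\rho_i\le C$ for $|i|\le3n$, and so $n\ge1/(Cu)$.

The number $u$ is as small as we like when $t_0$ and $\ell(P)$ are small. Otherwise a limit would give either a point of $K$ with $\sum\rho_i<\infty$, or a periodic orbit of $f$ with $\ell=0$.

*Step 1: $\ell(P)\ge u^5/2$.* With radii $u^2\rho_i$ the orbit is tame. By Lemma 2.6(a), every $x_i\in B(x_0,u^2)$ with $0\le i<n$ has $\rho_i>1/C_1$. There are therefore at most $C/u$ such points. So this ball contains a concentric shell of width $u^3/C$ disjoint from $P$. Let $m$ be the number of points of $P$ that the shell encloses, so that $1\le m\le C/u$.

Let $h_s$ be the homothety of ratio $e^{-s}$ about $x_0$, cut off to the identity across the middle third of the shell. Its $C^2$ distance to the identity is $O(su^{-4})$, which is small for $s\le u^5$. Continue $P$ as a periodic orbit of $\varphi_{\tau(s)}\circ h_s\circ f_t$, with $\chi\equiv1$, by imposing $v_0=v_n$ and $v_0^c=0$.

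The velocity equation has $m$ extra terms of size $O(u^2)$, all at times where $\rho_i$ is comparable to one. While the $\rho_i$ stay within a factor two of their initial values, (1) and domination give
$$|\dot\tau|\sum\rho_i^{-1}\le Cmu^2,\qquad |v_i|\le Cmu^2\rho_i .$$
Hence $\sum|v_i|+n|\dot\tau|\le Cmu$. For $s\le u^5$ the points move by $O(u^6)$, so they never reach the region of cut-off.

For a dominated cocycle, the variation of $\log\rho_k$ is at most $C$ times the sum of the variations of the matrices. So the $\rho_i$ do stay almost constant, and
$$d\ell/ds=-m+O(mu)\le-1/2 .$$
Since $\ell$ remains positive, Step 1 follows.

*Step 2: descent on the period.* Let $c_1$ be small. Suppose that some orbit satisfies
$$\ell(P)\le c_1\,(t_0-\Delta(P)),\tag{5}$$
and take one of least period. Choose its radii so that $\sum_{i<n}r_i=S:=2\ell(P)/\eta$. By Lemma 3.1 there are $0\le j<n$ and $j<k<j+n$ with $d(x_j,x_k)\le r_j$.

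The segments $[j,k]$ and $[k,j+n]$ are tame. By Lemma 2.6(a), $r_j/C_1<r_k<C_1r_{j+n}$. So Lemma 2.6(b) closes both of them. This gives periodic orbits $P_1,P_2$ of smaller periods, with
$$\Delta(P_i)\le\Delta(P)+CS\le\Delta(P)+\tfrac1{10}(t_0-\Delta(P)).$$
Neither satisfies (5), so $\ell(P_1)+\ell(P_2)>\frac95\ell(P)$.

On the other hand, $r_i\le CuS$ for $|i|\le3n$, and $S\ge u^5$ by Step 1. Lemma 2.7 therefore bounds the angles in (3) by $CuS\log(1/u)$. Lemma 3.3 bounds $\|A\|$. Thus
$$\ell(P_1)+\ell(P_2)\le\ell(P)+C\big(\varepsilon+C_\varepsilon u+u\log(1/u)\big)S .$$
Choose $\varepsilon\ll\eta$ first, and then $t_0$ and $c_1$ so that $u$ is small. The right side is then at most $\frac32\ell(P)$, a contradiction. So (5) never holds, and the proposition follows. ∎

### 3.2. Expansion away from a hole

The next proposition gives the property SH of [PS2]: every u-curve of length one contains a point along whose forward orbit the center is uniformly expanded.

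**Proposition 3.5.** *The center is uniformly expanded on the set $K_0$ of Lemma 2.1.*

*Proof.* It suffices to treat $K=\bigcap_{n\ge0}f^n(K_0)$. We first show that segments near $K$ can be closed at bounded cost.

*Claim.* Consider segments $x_0^k,\dots,x^k_{n_k}$ with $n_k\to\infty$, whose maximal distance to $K$ tends to zero. Along a subsequence, there are periodic orbits $Q_k$ of maps in $\mathcal V$ with
$$\ell(Q_k)\le\log\rho_{n_k}(x_0^k)+O(1).$$
Up to adding and removing boundedly many points, $Q_k$ consists of points $z_i$ with $d(z_i,x_i^k)=O(\theta^i+\theta^{n_k-i})$.

To prove it, assume that $x_0^k\to x$ and $x^k_{n_k}\to y$. The leaf $W^{uu}(y)$ meets $V$. By Lemma 3.2, some point of $V$ has an iterate in $W^{ss}_{loc}(x)$. So Lemma 2.4 gives $g\in\mathcal V$ and a connecting orbit, with a point $w\notin K$.

Take $\delta$ so small that $g=f$ on the $C\delta$-neighbourhood of $K$, and that $w$ lies outside it. For large $l$, the connecting orbit has points $a\in W^{uu}_\delta(y_{-l})$ and $b\in W^{ss}_\delta(x_l)$. Choose $b_k\in W^{ss}_{2\delta}(x_l^k)$ converging to $b$. The strong unstable leaf of $f^{n_k-2l}(b_k)$ contains a point $a_k$ converging to $a$. Its backward orbit is a segment $z_l,\dots,z_{n_k-l}=a_k$ at the required distance from the given one, and $z_l\to b$.

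Prolong this segment by $g$ in both directions, along the connecting orbit, until both ends are near $w$. Join the ends by a perturbation supported in a fixed small ball around $w$. Its size tends to zero. This proves the claim.

Since $\ell(Q_k)>0$, the claim shows that $K$ is admissible and that $\rho_n\ge1/C$ on $K$ for all $n\ge0$.

Suppose that the center is not uniformly expanded on $K$. For each $n$, some point of $K$ has $\rho_n\le2$, and hence $\rho_i\le2C$ for all $0\le i\le n$. In the limit we get an orbit, and then a minimal set $K'\subset K$, on which $\log\rho_n$ is bounded. By the Gottschalk–Hedlund theorem, $\log\rho_1=\psi\circ f-\psi$ on $K'$ for some continuous $\psi\ge0$.

Fix $L$, and give a segment of length $n$ in $K'$ the radii $Le^{\psi(x_i)}/n$. By Lemma 3.3, $\|A\|+\mathcal E\to0$ as $n\to\infty$. If two of its points were within $L/n$ of each other, Lemma 2.6(b) and (3) would give a periodic orbit near $K$ with $\ell=o(1)$. This contradicts Proposition 3.4.

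So there are segments in $K'$ of lengths $n_k$ whose points are $L_k/n_k$-separated, with $L_k\to\infty$. The orbits $Q_k$ given by the claim have bounded $\ell$. All but $O(\log n_k)$ of their points have $\gamma\ge L_k/(4n_k)$. This contradicts Lemma 3.1. ∎

**Corollary 3.6.** *For small $r$, any cu-disc of radius $r$ has an iterate of order between $1$ and $C\log(1/r)$ which meets any prescribed ball $B(x,r)$.*

*Proof.* After $O(\log(1/r))$ iterates, the strong unstable curve through the center of the disc meets $K_0$. The image of the disc then contains a cu-disc of radius $r^C$ centered in $K_0$. By Proposition 3.5 this grows to a fixed radius $\delta$ in $O(\log(1/r))$ more steps. Apply Lemma 3.2 to $x_{-m}$, where $m$ is a large multiple of $\log(1/r)$, and iterate $m$ more times. ∎

### 3.3. Extremal segments

**Proposition 3.7.** *If $f$ has no infinite tame orbit, then its center is uniformly expanded.*

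*Proof.* The hypothesis implies that $M$ is admissible. Let $c$ be given by Proposition 3.4. For a segment $x_0,\dots,x_n$ put $w_i=\rho_{i-n}(x_n)$ and
$$\Sigma=\Big(\sum_{i\le n}w_i^2\Big)^{1/2},\qquad \mathcal A=\max_k\Big|\sum_{k\le i<n}w_i\alpha(x_i)\Big|,\qquad \Phi=\max(\Sigma,\mu\mathcal A),$$
where $\mu$ is a small constant.

If $\Sigma$ is bounded over all segments, then $\sum_{i\le n}\rho_i^2\le C\rho_n^2$, and the center is uniformly expanded. Suppose that it is unbounded. Take a segment maximizing $\Phi$ among those of length at most $N$. We shall let $N\to\infty$.

*Step 1: $\Phi=\Sigma$ for this segment.* Suppose that $\Sigma<\mu\mathcal A$. Use radii $r_i=\xi w_i/\mathcal A$, where $\xi>0$ is a fixed number small enough for tameness. Then $\mathcal E=O(\mu)$, and $|A_n-A_k|=\xi$ for some $k$.

Move from $x_n$ along a center curve, in the direction that makes $a(A_n-A_k)$ negative. Let $z'$ and $z''$ be the points at distances $r_n$ and $2r_n$. By (4), as $\mu\to0$,
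$$\frac{w_k(z')}{w_k}=(1-\xi)^{-2}+o(1),\qquad \frac{w_k(z'')}{w_k}=(1-2\xi)^{-2}+o(1).$$
By maximality, the value of $\mathcal A$ for the segment ending at $z'$ is no larger than ours. Applying (4) to that segment, with the same final radius, gives
$$\frac{w_k(z'')}{w_k(z')}\le(1-\xi)^{-2}+o(1).$$
Since $(1-\xi)^2>1-2\xi$, this is impossible for small $\mu$. We fix such a $\mu$.

From now on the radii are $r_i=\varepsilon w_i/\Sigma$. Thus $\sum r_i^2=\varepsilon^2$ and $\|A\|\le2\varepsilon/\mu$. We fix $\varepsilon$ so small that the segment is tame and the errors in (3) are less than $c/100$.

We have $R\to0$ as $N\to\infty$. Indeed $r_n=\varepsilon/\Sigma\to0$. If some $r_j$ stayed bounded below, then $n-j\to\infty$, and a limit of the points $x_j$ would have an infinite tame orbit. We can therefore choose $m$ with
$$c\varepsilon^2/20\le\sum_{i\ge m}r_i^2\le c\varepsilon^2/10 .$$

*Step 2: the final part of the segment avoids itself.* We claim that
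$$d(x_j,x_k)>\max(r_j,r_k)\qquad\text{for }m\le j<k\le n.\tag{6}$$
Suppose that this fails. Lemma 2.6, estimate (3) and Proposition 3.4 give $r_k\ge e^{c/2}r_j$.

The leaf $W^{uu}_{loc}(x_j)$ meets a cs-disc of radius $Cr_k$ at $x_k$. The past of the intersection point is exponentially close to $x_0,\dots,x_j$, and its future follows $x_k,\dots,x_n$. This gives a shorter segment, in which the weights $w_i$ with $i\le j$ have been multiplied by almost $r_k/r_j$. Its value of $\Sigma^2$ is at least
$$e^{9c/10}(1-c/10)\,\Sigma^2>\Phi^2 .$$
This contradicts maximality.

*Step 3: closing.* There is a dyadic number $r\le R$ such that at least $r^{-3/2}$ indices $i\ge m$ satisfy $r\le r_i<2r$. Otherwise $\sum_{i\ge m}r_i^2$ would be $O(R^{1/2})$. Call these indices *good*, and let $p$ and $q$ be the first and the last of them.

Apply Corollary 3.6 to a cu-disc of radius $r^4$ at $x_q$ and to the ball $B(x_p,r^4)$. We get an orbit $z_p,\dots,z_{q+l}$ with $l\le C\log(1/r)$, such that
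$$d(z_i,x_i)\le Cr^3r_i\quad(p\le i\le q),\qquad d(z_p,z_{q+l})\le Cr^4 .$$
Close it by Lemma 2.2, using a bump function $\chi$ supported in $B(x_p,r/4)$. The perturbation has $C^2$ size $O(r^2)$.

As long as $d(z_i,x_i)\le r_i/10$, inequality (6) keeps $z_{p+1},\dots,z_q$ outside the support of $\chi$. On this stretch the velocities then have no center component and no forcing term. Moreover $|v_p^s|$ and $|v_q^u|$ are $O(r^4)$. Domination and (3) give $|v_i|\le Cr^3r_i$. So the condition $d(z_i,x_i)\le r_i/10$ holds throughout the deformation.

The resulting periodic orbit $Q$ has $\ell(Q)\le C\log(1/r)$, because $r_p$ and $r_q$ are comparable. By (6), a good point is at distance at least $r/2$ from all other $z_i$ with $p\le i\le q$. Each of the at most $l$ remaining points comes within $r/5$ of at most one good point. Lemma 3.1 gives
$$\eta\,(r^{-3/2}-l)\,\frac r5\le C\log(1/r),$$
which is false for small $r$. ∎

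### 3.4. Generic maps have no infinite tame orbit

For an open ball $U$, let $B_U(g)$ be the union of the strong unstable leaves of $g$ whose forward iterates all avoid $U$. This compact set depends upper semicontinuously on $g$. So the continuity points of $B_U$ are residual among $C^\infty$ maps.

**Lemma 3.8.** *If $f$ is $C^\infty$ and is a continuity point of $B_U$, then $B_U(f)=\emptyset$.*

*Proof.* Suppose not. By Lemma 2.1, some $z\in B_U(f)\cap V$ has an iterate in $K_0$. Its forward orbit stays away from $z$. We shall remove all the leaves of $B_U$ near $z$ by pushing in many places independently.

Use coordinates $(u,y)$ at $z$, where $u$ is the unstable coordinate, and let $\mathbf e$ be the unit vector of the center axis. Let $Z=\{|u|\le b,\ |y|\le Cb\}$. The u-curves passing very near $z$ cross $Z$ as graphs, well away from its sides.

Given $k$, choose evenly spaced intervals $I_1,\dots,I_k\subset(-b,b)$ of length $b/k$. Choose bump functions $\chi_j$ with disjoint supports in $Z$ and $|D\chi_j|\le Ck/b$, equal to one around the parts of these graphs over $I_j$. For $s\in[0,\zeta_0]^k$, with the maximum norm, put
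$$h_s=\mathrm{id}+\sum_j s_j\chi_j\mathbf e,\qquad g_s=h_s\circ f .$$
We shall choose $k$ large, then $b$ small, and then $\zeta_0$ small.

Call $(s,\psi)$ a *bad pair* if $h_s(\operatorname{graph}\psi)$ is a piece of a leaf of $B_U(g_s)$ passing very near $z$. By continuity, every $s$ belongs to a bad pair.

*Claim 1.* There is $c_2>0$, independent of $k$, with the following property. Given a graph $\psi$ as above, an index $j$, and an interval $J\subset[0,\zeta_0]$ of length $\zeta$, there is a subinterval $J'$ of length $c_2\zeta$ such that no bad pair $(s,\tilde\psi)$ has $s_j\in J'$ and $\|\tilde\psi-\psi\|_{C^0}\le c_2\zeta$.

Let $\Gamma$ be the graph of $\psi+\tau_0\mathbf e$ over the middle third of $I_j$, where $\tau_0$ is the midpoint of $J$. Its iterates follow those of $z$ until their length reaches a value independent of $b$. During the boundedly many further steps needed to make them long, a short curve loses at most one arc of length $O(b)$ per step to the doubled box $2Z$. The argument of Lemma 2.1 thus gives a point $x\in\Gamma$ which never returns to $2Z$ and eventually lands in $K_0$.

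Fix a small $\delta$. Give the orbit of $x$ the radii $\zeta\rho_i(x)/C$, up to the first time $n$ at which they reach $\delta$. By Proposition 3.5 their sum is $O(\delta)$, so the segment is tame.

By Lemma 3.2, a cu-disc of radius $\delta$ at $x_n$ contains a point $w_n$ such that a bounded iterate of every $g_s$ maps $B(w_n,\delta')$ into $U$. Here $\delta'>0$ depends only on $f$, $\delta$ and $U$. Pull $w_n$ back to a point $w_0$ near $x$. Some translate $\Gamma+\tau\mathbf e$ with $|\tau|\le\zeta/4$, slightly prolonged if necessary, meets $W^{ss}_{loc}(w_0)$ at a point $w$.

Any u-curve over $I_j$ passing within $2c_2\zeta$ of $w$ meets a cs-disc of radius $Cc_2\zeta$ at $w$. For small $c_2$, the $n$th image of that disc lies in $B(w_n,\delta')$. None of these orbits returns to $Z$ up to time $n$, so they are also $g_s$-orbits. This proves Claim 1.

*Claim 2.* There is $\delta_1>0$, independent of $k$, with the following property. Let $(s,\psi)$ and $(\tilde s,\tilde\psi)$ be bad pairs, so that their graphs are unstable leaves of $f\circ h_s$ and $f\circ h_{\tilde s}$. Suppose that the pre-orbits of their points over $u=0$ stay $\delta_1$-close for $m$ steps. Then
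$$\|\psi-\tilde\psi\|_{C^0}\le2|\psi(0)-\tilde\psi(0)|+o(1)|s-\tilde s|+C\theta^m,\tag{7}$$
where $o(1)\to0$ as $b\to0$ with $k$ fixed.

No ergodic measure of $f$ has a negative center exponent, by Lemma 2.6(a) applied to a typical recurrent point. So $\rho_{-i}\le C_\varepsilon e^{\varepsilon i}$ for every $\varepsilon>0$.

Take points of the two graphs with the same coordinate $u$, and let $d_i$ be the distance between their $i$th preimages. Their difference solves a linear equation close to the derivative cocycle of $f$, with forcing $O(|s-\tilde s|)$. Propagate its center-unstable part back from time $0$, and its stable part forward from time $-m$. For small $\delta_1$ this gives
$$d_i\le Ce^{2\varepsilon i}(d_0+|s-\tilde s|)+C\theta^{m-i}.$$
The first $N_b$ preimages avoid $Z$, where $N_b\to\infty$ as $b\to0$. Directions in the unstable cones are contracted exponentially. So, for small $\varepsilon$, the slopes at the two points differ by at most
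$$C\sum_{i\le m}\theta^id_i+C\theta^{N_b}\frac kb|s-\tilde s|+C\theta^m\ \le\ Cd_0+C\Big(1+\theta^{N_b}\frac kb\Big)|s-\tilde s|+C\theta^m,$$
after increasing $\theta$. Integrating over $|u|\le b$ proves (7).

*Counting.* Fix an integer $T\ge10/c_2$, an integer $m_1$ with $\theta^{m_1}\le1/T$, and a finite partition of $M$ of diameter less than $\delta_1$. Put $\zeta_p=\zeta_0T^{-p}$, and take $m_0$ with $C\theta^{m_0}\le\zeta_0$.

The *type of level $p$* of a bad pair consists of two data: the grid cube of side $\zeta_p$ containing $\psi(0)$, and the itinerary of the first $m_0+pm_1$ preimages of that point. Each type splits into at most $H$ types of the next level, where $H$ does not depend on $k$, $b$ or $\zeta_0$. We choose $k$ so that $H(1-1/T)^k\le1/2$.

Suppose that $n_p$ types of level $p$ occur for parameters in a cube of side $\zeta_p$. Divide it into $T^k$ equal subcubes. By (7), bad pairs over this cube with the same type of level $p+1$ have graphs within $c_2\zeta_p$ of each other. By Claim 1, each such type misses at least one of the $T$ slices in every coordinate direction. So it occurs in at most a proportion $(1-1/T)^k$ of the subcubes.

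Some subcube therefore carries at most $n_p/2$ types of level $p+1$. After finitely many steps we reach a cube with no bad pair, a contradiction. ∎

**Corollary 3.9.** *If $f$ is $C^\infty$ and is a continuity point of $B_U$ for all $U$ in a countable basis of balls, then $f$ has no infinite tame orbit.*

*Proof.* Suppose that $x$ has one. Choose $r_0$ so that $\|A\|+\mathcal E$ stays below half the threshold for tameness. By Lemma 3.8 and compactness, every strong unstable arc of length one meets $B(x,r_0)$ within a bounded number of iterates.

Apply this to an arc at $x_n$, with $n$ large, and pull back. We obtain a segment whose first points satisfy $d(z_i,x_i)\le C\theta^{n-i}$, and which ends in $B(x,r_0)$ after boundedly many further steps. Give it the initial radius $3r_0/2$. Since $r_i\to0$, we have $\sum_{i\le n}\theta^{n-i}r_i\to0$. Hölder continuity then shows that the new segment is tame and that its final radius tends to zero. Lemma 2.6(a) contradicts $(*)$. ∎

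### 3.5. Conclusion

*Proof of Theorem A.* Suppose that a nonempty open set $\mathcal U\subset\mathcal P$ contains no map with any of the three properties. By Lemma 2.3, its generic $C^\infty$ elements are transitive and have dense periodic points.

No map in $\mathcal U$ has periodic orbits $P,Q$ with $\ell(P)<0<\ell(Q)$. Otherwise a smooth transitive one would. Take an orbit going from near $Q$ to near $P$, and slide its initial point along a strong stable leaf into $W^u_{loc}(Q)$. The strong unstable leaf of its final point lies in $W^u(Q)$ and crosses $W^s_{loc}(P)$ transversally. This intersection persists under perturbation. Lemma 2.4, with $K=P\cup Q$, connects $P$ to $Q$ and so creates a heterodimensional cycle.

We may also assume that some map in $\mathcal U$ has a periodic orbit with $\ell>0$. In case (D), we replace all maps by their inverses if necessary. In case (E), let $A$ be the linear part, and perturb so that the fixed points of $f^2$ are nondegenerate. Their eigenvalues are positive, so sources have index $1$ and saddles have index $-1$. The Lefschetz number $\det(I-A^2)$ is positive, so there is a source.

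Shrink $\mathcal U$ so that this orbit persists. Then no map in $\mathcal U$ has an orbit with $\ell<0$. Nor does any have an orbit with $\ell=0$, since a small perturbation would make it negative. Thus a generic $C^\infty$ map in $\mathcal U$ satisfies $(*)$ and the hypothesis of Corollary 3.9. By Proposition 3.7 it is hyperbolic, a contradiction. ∎

## 4. Proof of Theorem B

Hyperbolic maps are structurally stable. Conversely, let $f$ be $C^2$-structurally stable and conjugate to an Anosov or expanding map $F$. Then $f$ is transitive and has dense periodic points; in case (D) this is Newhouse's theorem on codimension one Anosov diffeomorphisms [N].

In case (D) we may assume, passing to inverses, that the stable bundle of $F$ is one-dimensional. The stable sets of every map near $f$ are then countable unions of arcs in case (D), and countable sets in case (E). In neither case can they contain a cs-disc.

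It follows that no nearby map has a periodic orbit with $\ell<0$, and hence none has one with $\ell=0$. So $(*)$ holds. An infinite tame orbit would have a cs-disc in its stable set, by the consequence of Lemma 2.5, so there is none. Proposition 3.7 shows that $f$ is hyperbolic. ∎

## 5. An example

A $C^2$ circle covering of degree at least two whose periodic points are all hyperbolic and repelling is uniformly expanding [M2]. The following example shows that this fails in our setting. So the proofs above really need information about the neighbours of $f$.

Let $K\subset S^1$ be an infinite minimal set of $x\mapsto5x$. Let $\phi:S^1\to[0,1]$ be a smooth function vanishing exactly on $K$. Put
$$f(x,y)=\Big(5x,\ 2y-(1-\phi(x))\frac{\sin2\pi y}{2\pi}\Big).$$
The vertical derivative is $2-(1-\phi(x))\cos2\pi y$. It lies in $[1,3]$, and equals one exactly on $K\times\{0\}$. Since $3<5$, a wide horizontal cone is invariant and $f\in\mathcal P$.

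The set $K\times\{0\}$ is invariant and contains no periodic point. So every periodic point of $f$ is a hyperbolic source, but $f$ is not uniformly expanding.

Two points of the plane whose lifted orbits stay a bounded distance apart must lie on the same vertical line. But the lift strictly increases vertical distances, by a definite amount on each compact range of positive distances. So the two points coincide. The semiconjugacy from $f$ to its linear part [AR, §2] is therefore a conjugacy. By Theorem B, $f$ is not $C^2$-structurally stable.
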